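\documentclass[12pt]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\newcommand\R{\mathbb{R}}
\newcommand\Z{\mathbb{Z}}
\newcommand\C{\mathbb{C}}
\newcommand\BB{\mathfrak{B}}
\newcommand\XX{\mathfrak{X}}
\newcommand\cA{\mathcal{A}}
\newcommand\cE{\mathcal{E}}
\newcommand\cF{\mathcal{F}}
\newcommand\cG{\mathcal{G}}
\newcommand\cK{\mathcal{K}}
\newcommand\cL{\mathcal{L}}
\newcommand\cU{\mathcal{U}}
\newcommand\id{\mathrm{id}}
\newcommand\eps{\varepsilon}
\renewcommand\Re{\operatorname{Re}}
\renewcommand\Im{\operatorname{Im}}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\title{Growth of Sobolev norms near the stable V-states}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the classical stable V-states of the planar Euler equations are nonlinearly unstable in $H^s$ for every $s>\frac32$: arbitrarily small perturbations of the boundary become arbitrarily large. This holds for all the linearly stable Kirchhoff ellipses and, at small amplitude, for Burbea's $m$-fold patches and for the doubly connected patches that bifurcate from the annulus. The proof gives an instability criterion for a general V-state that is stable in the sense of the energy.
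\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Rigidly rotating vortex patches, or V-states, are the basic models of coherent vortices in a planar ideal fluid. Their existence theory is well developed. This paper is about the next question, namely whether a patch that starts very close to a V-state keeps a similar boundary for all time.

We identify the plane with $\C$ and consider the Euler equations
\begin{equation}\label{Euler}
\partial_t\omega+v\cdot\nabla\omega=0,\qquad v=\nabla^\perp\Delta^{-1}\omega .
\end{equation}
By Yudovich's theorem \cite{Y}, the datum $\mathbf 1_{D_0}$ generates a unique global solution $\mathbf 1_{D_t}$. If $\partial D_0$ is smooth, then $\partial D_t$ and its parametrization by the flow remain smooth \cite{Ch,BC}. The oldest noncircular V-states are Kirchhoff's ellipses. Following the computations of Deem and Zabusky \cite{DZ}, Burbea \cite{Bu} obtained a curve of $m$-fold V-states bifurcating from the disc for each $m\ge3$; see \cite{CCG,HMW} for its analyticity. For patches with one hole we recall the following result.

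\begin{theorem}[\cite{HHMV,HR}]\label{known}
Let $m\ge3$, let $b_m^*\in(0,1)$ be the root of $1+b^m=\frac m2(1-b^2)$, and let $0<b<b_m^*$. Two curves of $m$-fold V-states bifurcate from the annulus $\{b<|z|<1\}$, at the angular velocities
\[
\Omega_m^\pm=\frac{1-b^2}4\pm\frac{\sqrt{\Delta_m}}{2m},\qquad \Delta_m=\Big(\frac{1-b^2}2m-1\Big)^2-b^{2m}.
\]
When $b$ is close to $b_m^*$, the two curves join into a loop.
\end{theorem}

There is much evidence that these solutions are stable. Love \cite{Lo} found that an ellipse is linearly stable when its aspect ratio is below $3$. Beyond this value it is nonlinearly unstable \cite{GHS}. Energy methods give the orbital stability in Lebesgue norms of the stable ellipses and, under $m$-fold perturbations, of Burbea's patches of small amplitude, as long as the support stays confined \cite{Wa,Ta,CJ}. Quasi-periodic patches exist near ellipses \cite{BHM} and near annuli \cite{HHR}.

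On the other hand, the simulations of Dritschel \cite{Dr} suggest that shallow waves on a patch boundary always steepen. The corresponding amplitude equation for circular and flat interfaces is studied in \cite{BH,HMSZ,CDG,DCG}. The rigorous filamentation results near V-states, such as \cite{CJ}, use perturbations that are small in measure but not in $C^1$. For smooth vorticities, instability in strong norms comes from the shear between neighbouring streamlines \cite{Ko,AS}. That mechanism is not available here, since all the particles of a boundary curve of a V-state have the same period.

Let $\|\partial D\|_{H^s}$ be the sum of the $H^s$ norms of the constant speed parametrizations of the boundary curves. This quantity is invariant under rotations. We call a smooth $m$-fold patch $D$ \emph{strongly unstable in $H^s$} if, for all $\delta,K>0$, there are a smooth $m$-fold patch $D_0$ and a time $t>0$ such that suitable parametrizations of $\partial D_0$ and $\partial D$ are $\delta$-close in $H^s$, while
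\[
\|\partial D_t\|_{H^s}\ge K .
\]
Here is the main result.

\begin{theorem}\label{main}
The following V-states are strongly unstable in $H^s$ for every $s>\frac32$.
\begin{enumerate}
\item The Kirchhoff ellipses with semi-axes $1\pm Q$ and $Q^2\le\sqrt2-1$, with $m=2$. This covers all aspect ratios up to $4.6$, hence the whole range of Love.
\item For each $m\ge3$, all the V-states of sufficiently small amplitude on Burbea's curve.
\item For each $m\ge3$ and $b\in(0,b_m^*)$, all the V-states of sufficiently small amplitude on both curves of Theorem \ref{known}.
\end{enumerate}
\end{theorem}

The restriction $s>\frac32$ only says that the boundary is $C^1$. The perturbations keep the symmetry of the V-state, so they belong to the class in which the energy method gives stability. The theorem follows from a general criterion, Theorem \ref{crit}. The conclusion has the same form as the results of \cite{CKSTT} for the Schr\"odinger equation and of \cite{LMMT} for water waves. We do not construct a single orbit with unbounded norm, and we make no claim about the middle part of the loops.

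Let us describe the proof. Seen from a boundary particle, all short waves oscillate at the same frequency $\frac12$. Waves of slope $\sigma$ therefore interact resonantly on the time scale $\sigma^{-2}$, with a strength $\kappa$ that depends on the V-state. We write the contour equation as an ordinary differential equation in a scale invariant Besov space. This lets us average it uniformly with respect to the wavelengths. We then stack many weak wave packets of widely separated sizes at one particle. The averaged dynamics of the stack reduces to an explicit Riccati equation, whose solution compresses the boundary by an arbitrarily large factor. A last and shortest packet is amplified by this compression. The long waves are not resonant. They are controlled by the energy and removed by a change of variables.

The passage from a large Lagrangian deformation to the growth of a short packet is due to Koch \cite{Ko}. The use of many scales to create such a deformation goes back to Bourgain and Li \cite{BL}, and models with separated scales for patches appear in the work of Elgindi and Jeong \cite{EJ}. The oscillation at frequency $\frac12$ is also the basis of \cite{BH,KL}.

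Section \ref{S2} contains the boundary equations and the criterion. In Section \ref{S3} we expand the period map. Section \ref{S4} constructs the compressing solution, and Section \ref{S5} proves the criterion and applies it to the three families.

\section{Reminder and preliminaries}\label{S2}

We denote by $H$ the Hilbert transform, $He^{ikx}=-i\,\mathrm{sgn}(k)e^{ikx}$. On functions of mean zero, $e^{-tH/2}=\cos\frac t2-\sin\frac t2\,H$. An operator is \emph{smoothing} if it has a smooth kernel. An example is the commutator of $H$ with a smooth function. A map between Banach spaces is \emph{uniformly smooth} if it is $C^\infty$ and each of its derivatives is bounded.

\subsection{Besov spaces}
For a periodic function $f$ put $\omega_f(l)=\sup_{|y|\le l}\|f(\cdot+y)-f\|_{L^2}$. The space $\BB=B^{1/2}_{2,1}$ has the norm
\[
\|f\|_\BB=\|f\|_{L^\infty}+\int_0^1\omega_f(l)\,l^{-3/2}dl .
\]
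Replacing $L^\infty$ by $L^2$ gives an equivalent norm. This space is a Banach algebra of continuous functions, smooth functions are dense in it, and $\|f\|_\BB\lesssim\|f\|_{L^2}^{1/2}\|f\|_{H^1}^{1/2}$. We let $\XX$ be the space of periodic $f$ with $f'\in\BB$.

For a continuous function $\cK(\xi,y)$, periodic in $\xi$ and defined for $|y|\le l_0$, set
\[
\|\cK\|_*=\|\cK\|_{L^\infty}+\int_{-l_0}^{l_0}\|\nabla\cK(\cdot,y)\|_{L^2}|y|^{-1/2}dy .
\]
This is an algebra norm. By the chain rule and Taylor's formula, composition with a compactly supported smooth function is uniformly smooth on its bounded sets.

\begin{lemma}\label{sing}
The function $\mathcal Tf(\xi)=\mathrm{p.v.}\int_{-l_0}^{l_0}\cK(\xi,y)f(\xi-y)\frac{dy}y$ satisfies $\|\mathcal Tf\|_\BB\lesssim\|\cK\|_*\|f\|_\BB$.
\end{lemma}

\begin{proof}
Let $\mathcal T_l$ and $\mathcal T^l$ be the contributions of $|y|<l$ and $|y|>l$, and let $k(y)=\sum_\pm\|\nabla\cK(\cdot,\pm y)\|_{L^2}$. Pairing $y$ with $-y$ gives
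\[
\|\mathcal T_lf\|_{L^2}\lesssim\int_0^l\Big(\|\cK\|_{L^\infty}\omega_f(y)+\|f\|_{L^\infty}\int_0^yk\Big)\frac{dy}y .
\]
In $\partial_\xi\mathcal T^lf$ we write $f'(\xi-y)=-\partial_y[f(\xi-y)-f(\xi)]$ and integrate by parts. We find
\[
\|\partial_\xi\mathcal T^lf\|_{L^2}\lesssim\|\cK\|_{L^\infty}\Big(\frac{\omega_f(l)}l+\|f\|_{L^\infty}+\int_l^{l_0}\frac{\omega_f(y)}{y^2}dy\Big)+\|f\|_{L^\infty}\int_l^{l_0}\frac{k(y)}ydy .
\]
Since $\omega_{\mathcal Tf}(l)\le2\|\mathcal T_lf\|_{L^2}+l\|\partial_\xi\mathcal T^lf\|_{L^2}$, Fubini's theorem gives the result.
\end{proof}

\subsection{Boundary equations}
Fix $m\ge2$. From now on a V-state is a bounded open set $D$ with the following properties. Its boundary consists of finitely many smooth Jordan curves $\Gamma_1,\Gamma_2,\dots$, each invariant under the rotation of angle $2\pi/m$. The function
\[
\Psi_D(z)=\frac1{2\pi}\int_D\log|z-\zeta|\,dA(\zeta)-\frac\Omega2|z|^2
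\]
is constant on each $\Gamma_j$, and its outer normal derivative is positive.

In the rotating frame the velocity is $i\nabla\Psi_D$. We choose $\gamma_j:\R\to\Gamma_j$ and $\nu_j>0$ such that the particles move as $\gamma_j(x+\nu_jt)$ and the shift $x\mapsto x+2\pi$ is the rotation of angle $\pm2\pi/m$. Near $\Gamma_j$ we use area preserving coordinates $\Theta_j(x,y)$, where $\Theta_j(x,\cdot)$ runs along the normal line at $\gamma_j(x)=\Theta_j(x,0)$ and $D=\{y<0\}$. Then
\begin{equation}\label{frame}
\partial_y\Theta_j(x,0)=-i\gamma_j'/|\gamma_j'|^2,
\end{equation}
and a stream function $\psi$ generates the motion $\dot x=\psi_y$, $\dot y=-\psi_x$.

A collection $\eta=(\eta_j)$ of small $2\pi$-periodic functions defines a patch $D_\eta$ bounded by the graphs $y=\eta_j(x)$. We omit the index $j$ when we work on all the curves at once. In the rotating frame \eqref{Euler} becomes
\begin{equation}\label{graph}
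\partial_t\eta=-\partial_x\Phi(\eta),\qquad\Phi(\eta)(x)=\Psi_{D_\eta}\big(\Theta(x,\eta(x))\big).
\end{equation}
Up to the factor $m$, the function $\Phi$ is the $L^2$ gradient of the conserved energy
\[
\mathcal H=\frac1{4\pi}\iint_{D_\eta\times D_\eta}\log|z-\zeta|-\Omega J,\qquad J=\frac12\int_{D_\eta}|z|^2 .
\]
The quantity $J$ and the mean of each $\eta_j$ are conserved as well. Differentiating $\Phi$ gives
\begin{equation}\label{DPhi}
D\Phi(\eta)h=V(\eta)h+\cG_\eta h .
\end{equation}
Here $V(\eta)$ is the value of $\partial_y\Psi_{D_\eta}$ on the graph. The operator $\cG_\eta$ has the kernel $\frac1{2\pi}\log|\Theta(x,\eta(x))-\Theta(x',\eta(x'))|$ and integrates in $x'$ over the whole boundary. We set
\[
\cL=D\Phi(0),\qquad\cA=-\partial_x\cL,\qquad\varrho=\tfrac12|\gamma|^2 .
\]
On the $j$-th curve, $\cA$ equals $-\nu_j\partial_x-\frac12H$ modulo a smoothing operator. We let it act on functions having mean zero on each curve. The gradient of $J/m$ at $\eta=0$ is $\varrho$. Infinitesimal rotations are the multiples of $\varrho'$, so $\cL\varrho'=0$.

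\begin{lemma}\label{weak}
If $\|\eta\|_{C^1}$ is small and $\|\eta\|_{L^2}\le\lambda\le\frac12$, then
\[
\|\nabla\Psi_{D_\eta}\circ\Theta(\cdot,\eta)-\nabla\Psi_D\circ\gamma\|_{L^2}\lesssim\lambda|\log\lambda|,\qquad
\|\Phi(\eta)-\Phi(0)-\cL\eta\|_{L^1}\lesssim\lambda^2|\log\lambda| .
\]
Moreover $D\Phi(\eta)\to\cL$ as operators on $L^2$ when $\|\eta\|_{C^1}\to0$.
\end{lemma}

\begin{proof}
The field $\nabla\Psi_D$ is Lipschitz. Consider the velocity created at $\Theta(x,\eta(x))$ by the symmetric difference of $D_\eta$ and $D$. The part $|x'-x|<\lambda$ contributes $O(\lambda|\log\lambda|)$. The rest of the same curve contributes at most $C\int_{|x'-x|>\lambda}|\eta(x')|\,|x-x'|^{-1}dx'$, and the other curves contribute $O(\lambda)$. Young's inequality gives the first estimate.

The kernel of $\cG_\eta-\cG_0$ is bounded both by $C\|\eta\|_{C^1}$ and by $C(|\eta(x)|+|\eta(x')|)/|x-x'|$. We use the first bound for $|x-x'|<\lambda$ and the second elsewhere, and integrate \eqref{DPhi} from $0$ to $\eta$. This gives the second estimate. The last claim follows from the first kernel bound and the uniform convergence of $V(\eta)$.
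\end{proof}

\subsection{An instability criterion}
We single out the curve $\Gamma_1$ and write $\nu=\nu_1$. Define
\begin{equation}\label{cd}
d=\frac1{|\gamma_1'|^2},\qquad c=\Big(\frac12-2\Omega-2\nu\Im\frac{\gamma_1''}{\gamma_1'}\Big)d=\sum_{k\in\Z}c_ke^{ikx}.
\end{equation}
Let $\cE$ be the space of $L^2$ functions that have mean zero on each curve and are orthogonal to $\varrho$ and $\varrho'$. A V-state with $\varrho'\neq0$ is \emph{admissible} if the following conditions hold.
\begin{itemize}
\item[(H1)] There is $c_*>0$ such that $\langle\cL h,h\rangle\ge c_*\|h\|_{L^2}^2$ on $\cE$.
\item[(H2)] The number $\nu$ is rational, and $\nu\Z$ contains none of $\frac12,1,\frac32$.
\item[(H3)] There are $c_*,C>0$ such that $\mathrm{dist}(il\nu,\mathrm{spec}\,\cA)\ge c_*l^{-C}$ for all integers $l\ge1$.
\item[(H4)] The following number is not zero:
\[
\kappa=\frac1{4\pi}\int_0^{2\pi}d^2\,dx+\sum_{k\in\Z}\frac{|c_k|^2}{k\nu+\frac12}.
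\]
\end{itemize}
Condition (H1) is the usual energy condition for \emph{stability}. Condition (H2) holds for every fraction whose reduced numerator is at least $4$, hence on a dense set.

\begin{theorem}\label{crit}
Let $s>\frac32$. Every admissible V-state, and every smooth $H^s$ limit of admissible V-states, is strongly unstable in $H^s$.
\end{theorem}

Strong instability passes to limits by its definition, so only the first claim needs a proof.

\subsection{Lagrangian formulation}
We perturb only $\Gamma_1$ and parametrize it as $z(\xi)=\Theta_1(X(\xi),Y(\xi))$, where $X-\id$ and $Y$ are $2\pi$-periodic. Its graph function is $\eta=Y\circ X^{-1}$. We work in the convex sets
\[
\cU_M=\big\{(X,Y):\ \|X-\id\|_\XX+\|Y\|_\XX<M,\ \ \min X'>1/M\big\}.
\]
Let $\mathcal N(X,Y)$ be the velocity $(\partial_y\Psi_{D_\eta},-\partial_x\Psi_{D_\eta})$ along the curve. Let $v(\xi)$ be the same velocity in the fixed frame, as a complex number, and put $w=z_\xi$.

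\begin{lemma}\label{lag}
The map $\mathcal N$ is uniformly smooth, with values in $\XX^2$, on the part of $\cU_M$ where $\|Y\|_{L^\infty}$ is small. At a smooth curve, a variation $h$ of $z$ produces the variation
\begin{equation}\label{dv}
\delta v=\frac i4h+\Big(v_\xi-\frac i4w\Big)\frac{\bar h}{\bar w}-\frac i{2\bar w}H\big[\Im(\bar wh)\big]+\mathcal Sh .
\end{equation}
Here $\mathcal S$ is smoothing, and each derivative of its kernel is bounded by a polynomial in some $C^k$ norm of $z$.
\end{lemma}

\begin{proof}
The Cauchy--Pompeiu formula gives $\bar v=\frac1{4\pi}\oint_{\partial D_\eta}\frac{\bar\zeta-\bar z}{\zeta-z}d\zeta$. The fixed curves contribute a smooth function of $z$. For the moving curve write $z(\xi)-z(\xi-y)=yW(\xi,y)$ with $|y|\le\pi m$. Its contribution to $\bar v_\xi$ is
\[
\frac1{4\pi}\,\mathrm{p.v.}\int\Big(\frac{\bar w(\xi)}{W}-\frac{w(\xi)\overline W}{W^2}\Big)w(\xi-y)\frac{dy}y .
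\]
The function $W$ is linear in $w$, and $|W|$ is bounded below on $\cU_M$. Since $y\partial_\xi W=w(\xi)-w(\xi-y)$ and $y\partial_yW=w(\xi-y)-W$, we have $\|W\|_*\lesssim\|w\|_\BB$. The first claim now follows from Lemma \ref{sing}.

Next we differentiate the contour integral and integrate by parts. With $h=0$ on the fixed curves, we obtain
\[
\delta\bar v(\xi)=\frac i{2\pi}\,\mathrm{p.v.}\int\frac{\Im\big[\overline{(h(\xi)-h(\xi'))}\,w(\xi')\big]}{z(\xi)-z(\xi')}d\xi' .
\]
The part containing $h(\xi')$ equals $\frac i{2w}H[\Im(\bar wh)]$ plus a smoothing operator applied to $\Im(\bar wh)$. Because $\mathrm{p.v.}\oint\frac{d\zeta}{z-\zeta}=-i\pi$, the other part has the form $-\frac i4\bar h+\mathsf a(\xi)h$. The choice $h=w$ is a shift of the parameter, for which $\delta v=v_\xi$. This determines $\mathsf a$ and proves \eqref{dv}.
\end{proof}

Suppose that $z_t=v$ and $h_t=\delta v$, and let $\theta=\arg w$. Then \eqref{dv} says that, modulo smoothing terms,
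\begin{equation}\label{scal}
\partial_t\Im(\bar wh)=-\tfrac12H\Im(\bar wh),\qquad
\partial_t\Re\frac hw=\Big(2\theta_t-\frac12\Big)\frac{\Im(\bar wh)}{|w|^2}.
\end{equation}

\section{Taylor expansion}\label{S3}

In this section (H2) holds, and $T>0$ is a common period of $e^{i\nu t}$ and $e^{it/2}$.

\subsection{General formulae}
We still perturb only $\Gamma_1$. Write $\cG_0=\cG^\flat+R_0$, where $\partial_x\cG^\flat=\frac12H$ and $R_0$ is smoothing. Let $R_1$ have the kernel $\frac1{2\pi}\partial_y\log|\Theta_1(x,y)-\gamma_1(x')|$ at $y=0$. This is a double layer kernel by \eqref{frame}, so it is smooth. From \eqref{DPhi},
\[
D^2\Phi(0)[\eta,h]=(DV(0)\eta)\,h+\eta R_1h+R_1^*(\eta h).
\]
This expression is symmetric in $(\eta,h)$. Taking $h=1$ shows that $DV(0)-R_1$ is a multiplication operator. At the V-state we have $h/w=\delta X-id\,\delta Y$, so the second equation in \eqref{scal} identifies the multiplier as the function $c$ of \eqref{cd}.

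We define the \emph{model equation} by subtracting from $\Psi_{D_\eta}$ the smooth stream function
\begin{equation}\label{chi}
\chi[\eta](x,y)=R_0\eta(x)+\tfrac12R_1^*(\eta^2)(x)+y\,R_1\eta(x).
\end{equation}
In the variables $(X,Y)$ these are integral operators with smooth kernels. Hence the model is a differential equation in $\XX^2$ with a uniformly smooth vector field. It conserves the mean of $\eta$, and by construction
\begin{equation}\label{model}
\partial_t\eta+\partial_x\big(\nu\eta+\tfrac12c\eta^2\big)+\tfrac12H\eta=O(\eta^3),\qquad\partial_tX=\nu+c(X)Y+O(Y^2).
\end{equation}
Its solutions include $(X+\nu t,0)$. For $(X,u)\in\cU_M$ and $|\sigma|\le\sigma_0(M)$, the solution starting at $(X,\sigma u)$ therefore exists on $[0,T]$ and is uniformly smooth in $(\sigma,X,u)$.

The flow commutes with shifts of $\xi$. Differentiating this relation, as in \cite{EM}, shows that the $C^k$ norm of the solution is bounded by a polynomial in the $C^{k+2}$ norm of the data. From now on we subtract $\nu T\in2\pi\Z$ from $X$ after each period.

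\begin{proposition}\label{period}
There is a uniformly smooth map $(\sigma,U)\mapsto\cF_\sigma(U)=(\cF_\sigma^1,\cF_\sigma^2)(U)\in\XX^2$ on $(-\sigma_0,\sigma_0)\times\cU_M$ with the following property. If $U=(X,u)$ and $\int u\,dX=0$, the model solution starting at $(X,\sigma u)$ equals at time $T$
\[
\big(X+\sigma^2T\cF^1_\sigma(U),\ \sigma u+\sigma^3T\cF^2_\sigma(U)\big).
\]
Moreover $\|\cF_\sigma(U)\|_{L^2}\lesssim\|u\|_{L^2}^{a_0}$ for some $a_0=a_0(M)>0$.
\end{proposition}

\begin{proof}
By density we may compute the Taylor coefficients in $\sigma$ for smooth data. In the frame moving at speed $\nu$, the first order term of $\eta$ is $\eta^{(1)}=e^{-tH/2}\eta_0$. The first order displacement at time $T$ is
\begin{equation}\label{nodrift}
\int_0^Tc(x+\nu t)\,\eta^{(1)}(t,x)\,dt=0,
\end{equation}
because $\frac12\notin\nu\Z$. The second order term of $\eta(T)$ is
\[
-\frac12\int_0^Te^{-(T-t)H/2}\partial_x\big[c(x+\nu t)(\eta^{(1)})^2\big]dt .
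\]
The integrand has only the time frequencies $k\nu\pm\frac12$ and $k\nu\pm\frac32$, so this term vanishes too. Since $Y=\eta\circ X$, Taylor's formula defines $\cF_\sigma$ when $\int u\,dX=0$. We extend it to all $U$ by first subtracting from $u$ its mean with respect to $dX$.

Lemma \ref{weak} and Osgood's inequality show that $X(t)-X-\nu t$ and $Y(t)$ are $O(\|u\|_{L^2}^{2a_0})$ in $L^2$, for some $a_0>0$ and all $|\sigma|\le\sigma_0$. Their derivatives of order six in $\sigma$ are bounded. By interpolation, their derivatives of order at most three in $\sigma$ are $O(\|u\|_{L^2}^{a_0})$. This gives the last estimate.
\end{proof}

We write $\cF=\cF_0$. The next statement describes the effect of a small smooth external field.

\begin{proposition}\label{forced}
Let $U=(X,u)\in\cU_M$ be smooth with $\int u\,dX=0$, and let $Y=\sigma u$. Add to the model a stream function $\chi(t,x,y)$, continuous in time, with $\|\chi(t)\|_{C^k}\le C_k\lambda$ for all $k$, where $\lambda\le\sigma$. Then, in $\XX$,
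\begin{align*}
X(T)&=X+A(X)+\sigma^2T\cF^1_\sigma(U)+O(\lambda\sigma),\\
Y(T)&=Y\big(1-A'(X)\big)+\rho(X)+\sigma^3T\cF^2_\sigma(U)+O(\lambda\sigma^2).
\end{align*}
The functions $A$ and $\rho$ are $O(\lambda)$ in every $C^k$. If $\chi_0$ and $\chi_1$ denote $\chi$ and $\partial_y\chi$ at $y=0$, then
\[
A(x)=\int_0^T(\chi_1+c\zeta)(t,x+\nu t)\,dt,\qquad\big(\partial_t+\nu\partial_x+\tfrac12H\big)\zeta=-\partial_x\chi_0,\quad\zeta(0)=0 .
\]
\end{proposition}

\begin{proof}
We expand the difference between the forced and the free solution in $(Y,\chi)$. Every term contains $\chi$. The stated errors therefore cover the terms of degree at least two in $X(T)$ and at least three in $Y(T)$. The linear term of $X(T)$ is $A(X)$.

In the moving frame, the linear term of $\eta(T)$ is $\eta_0+\zeta(T)$, and the quadratic term is
\[
-\int_0^Te^{-(T-t)H/2}\partial_x\Big[(\chi_1+c\zeta)e^{-tH/2}\eta_0+\chi_1\zeta+\tfrac12c\zeta^2\Big]dt .
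\]
Commuting $H$ with $\chi_1+c\zeta$, we see that this equals $-\partial_x(A\eta_0)$ plus a function that is $O(\lambda)$ in every $C^k$. We substitute in $Y(T)=\eta(T)\circ X(T)$. The terms $A\eta_0'$ cancel, and the formula follows.
\end{proof}

\subsection{Explicit formula at small scales}
Fix a smooth function $\hat g\ge0$ supported in $(1,2)$ with $\int\hat g=1$. Put
\[
g(x)=\int\hat g(k)e^{ikx}dk,\qquad g_\eps(\xi)=\sum_{l\in\Z}g\Big(\frac{\xi+2\pi l}\eps\Big).
\]
The frequencies of $g_\eps$ lie in $(1/\eps,2/\eps)$, and $g_\eps(0)\to1$. Let $G_\eps$ be the primitive of $g_\eps$ with mean zero. It is bounded in $\XX$, it satisfies $HG_\eps=-iG_\eps$, and $\|G_\eps\|_{H^s}\approx\eps^{3/2-s}$. For $(q,p)\in\C^2$ we define the wave packet
\[
\Pi_\eps(q,p)=\big(\Re(qG_\eps),\Re(pG_\eps)\big).
\]

To $U=(X,u)$ we attach its local data at $\xi=0$:
\[
(\alpha,\beta)=U'(0),\qquad(\dot\alpha,\dot\beta)=\cF(U)'(0),\qquad S(U)=(f'+iHf')(X(0)),\quad f=u\circ X^{-1}.
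\]
By \eqref{model}, the slope of the curve at this particle is $\sigma\Re(Se^{it/2})+O(\sigma^2)$. Thus $S$ is given by Taylor coefficients of the flow, and it is uniformly smooth on $\cU_M$.

\begin{proposition}\label{frozen}
There is an integer $N_0$ with the following property. Let $\eps\to0$, and let $(q,p)$ be bounded. Let $U=U^\eps\in\cU_M$ be smooth, with $U-(\id,0)\to0$ in $L^2$ and $\|U-(\id,0)\|_{C^{N_0}}\le\eps^{-1/N_0}$. Put $B=\alpha p-\beta q$. Then
\[
D\cF(U)\Pi_\eps(q,p)=\Pi_\eps(\dot q,\dot p)+o(1)\ \text{ in }\XX^2,\qquad DS(U)\Pi_\eps(q,p)=\frac B{\alpha^2}+o(1).
\]
The pair $(\dot q,\dot p)$ is determined by the following relations, in which the dot obeys the Leibniz rule:
\begin{equation}\label{amp}
(\alpha p-\beta q)^{\displaystyle\cdot}=0,\qquad\Big(\frac q\alpha\Big)^{\displaystyle\cdot}=-i\kappa\,\frac{\bar SB}{\alpha^2}.
\end{equation}
\end{proposition}

\begin{proof}
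We fix a small $\sigma>0$ and let $\eps\to0$. Subtracting the mean changes $U$ and the variation by $o(1)$. Consider the model solution starting at $(X,\sigma u)$. As in the proof of Proposition \ref{period}, it converges to $(\xi+\nu t,0)$ in $L^2$. It is Lipschitz in $\xi$, so it converges uniformly, and so does its time derivative.

\emph{Freezing the coefficients.} By Lemma \ref{lag}, the linearized equation has the form $h_t=\mathbf ah+\mathbf bHh+\mathcal Sh$ with matrix coefficients $\mathbf a,\mathbf b$. The term \eqref{chi} contributes a smoothing operator and a multiplier that tends to zero. We have
\[
\|(\mathbf a-\mathbf a(0))G_\eps\|_{H^2}\lesssim\eps^{1/2}\|\mathbf a\|_{C^2},
\]
and the same holds for $\mathbf b$. The norms of $\mathbf a,\mathbf b$ and $\mathcal S$ are polynomial in a fixed $C^k$ norm of $U$. If $N_0$ is large, we may thus drop $\mathcal S$ and freeze the coefficients at $\xi=0$, with a residual $o(1)$ in $\XX^2$. The linearized flow is uniformly bounded on $\XX^2$. Hence the variation equals $\Pi_\eps(q(t),\sigma p(t))+o(1)$, where $(q(t),p(t))$ solves the frozen form of \eqref{scal}.

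\emph{The frozen system.} Write $(X_\xi,Y_\xi)(t,0)=(\alpha(t),\sigma\beta(t))$, and evaluate $c$ and $d$ at $\nu t$. In what follows we omit the terms $o(1)$. By \eqref{frame},
\[
w=e^{i\Omega t}\gamma_1'(\nu t)\,\big(\alpha(t)-i\sigma d\beta(t)\big).
\]
For the variation $h$ of $z$ we then have $\Im(\bar wh)=-\sigma\Re(B(t)G_\eps)$ and $\Re(h/w)=\Re(P(t)G_\eps)$, where
\[
B(t)=\alpha p-\beta q,\qquad P(t)=\frac q\alpha+\frac{\sigma^2d^2\beta B}{\alpha(\alpha^2+\sigma^2d^2\beta^2)}
\]
and all quantities are taken at time $t$. So \eqref{scal} becomes
\begin{equation}\label{BP}
B(t)=Be^{it/2},\qquad P'(t)=\sigma\Big(\frac12-2\theta'(t)\Big)\frac{B(t)}{|w|^2}.
\end{equation}

Let $s_1(t)=\Re(Se^{it/2})$ and $\alpha_1(t)=\int_0^tc\,s_1$. By \eqref{model}, we have in $C^1([0,T])$
\[
\beta(t)=\alpha s_1(t)+O(\sigma),\qquad\alpha(t)=\alpha\big(1+\sigma\alpha_1(t)\big)+O(\sigma^2).
\]
Therefore
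\[
P(T)-P(0)=\frac{\sigma B}{\alpha^2}\int_0^Te^{it/2}\big[c-2\sigma c\alpha_1+2\sigma d\,(ds_1)'\big]dt+O(\sigma^3).
\]
The integral of $ce^{it/2}$ vanishes. The terms proportional to $S$ have frequencies in $1+\nu\Z$ or $\frac12+\nu\Z$, so their integrals vanish too. The terms proportional to $\bar S$ have the time averages
\[
\big\langle-2e^{it/2}c\alpha_1\big\rangle=-i\bar S\sum_k\frac{|c_k|^2}{k\nu+\frac12},\qquad
\big\langle2e^{it/2}d\,(ds_1)'\big\rangle=-\frac i2\bar S\,\langle d^2\rangle .
\]
Hence $P(T)-P(0)=-i\kappa\sigma^2T\bar SB/\alpha^2+O(\sigma^3)$.

\emph{Conclusion.} Over one period $B(t)$ returns to $B$, while $(\alpha,\beta)$ changes by $\sigma^2T(\dot\alpha,\dot\beta)+O(\sigma^3)$. So the second term of $P$ changes by $O(\sigma^4)$, and
\[
(q,p)(T)=(q,p)+\sigma^2T(\dot q,\dot p)+O(\sigma^3).
\]
Since $D\cF_\sigma=D\cF+O(\sigma)$ in operator norm, we obtain
\[
\limsup_{\eps\to0}\|D\cF(U)\Pi_\eps(q,p)-\Pi_\eps(\dot q,\dot p)\|_{\XX^2}\le C\sigma .
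\]
The left side does not depend on $\sigma$, so it is zero. Finally, the variation of the slope $\sigma\beta(t)/\alpha(t)$ is $\sigma\Re(Be^{it/2})/\alpha^2+O(\sigma^2)$. The same argument at $t=0$ and $t=\pi$ gives the formula for $DS$.
\end{proof}

\section{A compressing solution of the reduced equation}\label{S4}

We now assume (H4) and construct approximate solutions of $\partial_\tau U=\cF(U)$. Proposition \ref{frozen} suggests stacking a continuum of packets, indexed by $r$, at the particle $\xi=0$. The data $(\alpha,\beta,S)$ accumulated up to level $r$ should then start from $(1,0,0)$ at $r=0$ and satisfy
\begin{equation}\label{stack}
\partial_r(\alpha,\beta)=\Re(q,p),\quad\partial_rS=\frac B{\alpha^2},\quad\partial_\tau B=0,\quad\partial_\tau\frac q\alpha=-i\kappa\frac{\bar SB}{\alpha^2},
\end{equation}
where $B=\alpha p-\beta q$.

For $\kappa=1$ there is an explicit solution on $0\le\tau<1$, $0\le r\le2$:
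\begin{equation}\label{explicit}
\begin{array}{llll}
0\le r<1:&\alpha=1,&S=r,&B=1,\\[1mm]
1\le r\le2:&\alpha=1-\tau(r-1),\quad&S=1-i(r-1)/\alpha,\quad&B=-i,
\end{array}
\end{equation}
completed by
\[
\beta=\alpha\Re S,\qquad q=-i\alpha\int_0^\tau\frac{\bar SB}{\alpha^2}d\tau',\qquad p=\frac{B+\beta q}\alpha .
\]
Indeed, on the first interval $q=-ir\tau$ and $\Re p=1$. On the second one, $\Re q=\Re p=-\tau$ and $\partial_rS=-i/\alpha^2$. There $\Im S$ solves the Riccati equation $\partial_\tau\Im S=-(\Im S)^2$. For general $\kappa$ we replace $\tau$ by $|\kappa|\tau$, and we also take complex conjugates if $\kappa<0$.

Fix $L>1$ and let $\tau_*=(1-1/L)/|\kappa|$, so that $\alpha(\tau_*,2)=1/L$. Given a large integer $N$ and a small $\eps_1>0$, set
\[
\eps_{j+1}=\eps_j^{2N_0^2},\qquad\mu_j=\frac1N\ \ (j\le2N),\qquad\mu_{2N+1}=\mu=N^{-1/2},\qquad\eps=\eps_{2N+1}.
\]
Define
\[
U^j(\tau)=(\id,0)+\sum_{l=1}^j\mu_l\,\Pi_{\eps_l}\Big((q,p)\big(\tau,\tfrac{l-1}N\big)\Big),\qquad U^{\rm app}=U^{2N+1}.
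\]
Since $q=0$ at $\tau=0$, we have $U^{\rm app}(0)=(\id,u_0)$, where $u_0$ is a trigonometric polynomial with frequencies larger than $1/\eps_1$.

\begin{proposition}\label{app}
There are $M$ and $C$, depending on $L$ but not on $N$, with the following property. If $N$ is large and then $\eps_1$ is small, $U^{\rm app}(\tau)\in\cU_M$ and
\[
\|\partial_\tau U^{\rm app}-\cF(U^{\rm app})\|_{\XX^2}\le C/N\qquad\text{for }0\le\tau\le\tau_* .
\]
\end{proposition}

\begin{proof}
Since $\sum\mu_j\le3$, the $U^j$ and their $\tau$-derivatives are bounded. At any given $\xi$, all the numbers $g_{\eps_l}(\xi)$ but at most one are $o(1)$-close to $0$ or $1$. Those close to $1$ form an initial segment of indices. So the first component of $\partial_\xi U^j$ is a Riemann sum for some $\alpha(\tau,r)\ge1/L$, up to $O(\mu)$. Thus $U^j\in\cU_M$ for a suitable $M$.

In the same way, for $j\le2N$,
\[
\partial_\xi U^j(\tau,0)=(\alpha,\beta)(\tau,j/N)+O(1/N),
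\]
and this also holds for the $\tau$-derivatives. By the choice of scales, Proposition \ref{frozen} applies to $U^{j-1}$ and the packet of size $\eps_j$. It applies uniformly in $\tau$, since it holds along every sequence. Taylor's formula, summed over the levels, gives
\[
S(U^j(\tau))=S(\tau,j/N)+O(1/N)\qquad(j\le2N).
\]

Let $e_j=\sup_\tau\|\partial_\tau U^j-\cF(U^j)\|_{\XX^2}$, so that $e_0=0$. The local data $(\dot\alpha,\dot\beta)$ of $U^{j-1}$ differ from $\partial_\tau(\alpha,\beta)(\tau,\frac{j-1}N)$ by $O(e_{j-1}+1/N)$. The solution of \eqref{amp} is affine in $(\dot\alpha,\dot\beta)$. Comparing \eqref{amp} with \eqref{stack}, and using the bound on $D^2\cF$, we get
\[
e_j\le e_{j-1}+C\mu_j\big(e_{j-1}+1/N\big)+C\mu_j^2+o(1).
\]
Since $\sum\mu_j^2=3/N$, Gronwall's lemma gives $e_{2N+1}\le C/N$.
\end{proof}

\section{Proof of the main theorem}\label{S5}

\subsection{Proof of Theorem \ref{crit}}
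Let $D$ be admissible and suppose that it is not strongly unstable. Then there are $\delta_0,K_0>0$ such that every smooth $\eta$ with $\|\eta\|_{H^s}\le\delta_0$ generates a patch satisfying $\|\partial D_t\|_{H^s}\le K_0$ for all $t\ge0$.

We fix $L$, then $N$, and let $\eps_1\to0$. We perturb only $\Gamma_1$, taking
\[
\eta_1(0)=\sigma u_0,\qquad\sigma=\delta\mu^{-1}\eps^{s-3/2}.
\]
The last packet dominates the $H^s$ norm. Hence $\|\eta(0)\|_{H^s}\le\delta_0$ for small $\eps_1$, provided $\delta$ is a small multiple of $\delta_0$, independent of $L$ and $N$.

We have $\|\eta(0)\|_{L^2}\lesssim\sigma\eps_1^{3/2}$, and $\eps$ is a fixed power of $\eps_1$. So there is $a\in(0,1)$ such that
\[
\|\eta(0)\|_{L^2}\le\lambda:=\sigma^{1+a}.
\]
The products of $\eta(0)$ with $\varrho$ and $\varrho'$ are smaller than any power of $\eps_1$, hence smaller than $\lambda^2$.

\medskip
\noindent\emph{Step 1: the energy estimate.} We use a frame with angular velocity $\Omega+\varpi(t)$, in which \eqref{graph} reads
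\[
\partial_t\eta=-\partial_x\Big(\Phi(\eta)-\frac\varpi2|\Theta(\cdot,\eta)|^2\Big).
\]
We choose $\varpi$ so that $\langle\eta,\varrho'\rangle$ is constant. This is possible as long as $\|\eta\|_{C^1}$ is small, because $\varrho'\ne0$. During this time the bound on $\|\partial D_t\|_{H^s}$ gives
\begin{equation}\label{K1}
\|\eta(t)\|_{H^s}\le K_1,
\end{equation}
where $K_1$ depends only on $D$, $s$ and $K_0$.

The conservation of $J$ gives $|\langle\eta,\varrho\rangle|\lesssim\|\eta\|_{L^2}^2+\lambda^2$. The conservation of $\mathcal H$, the last claim of Lemma \ref{weak} and (H1) then give $\|\eta\|_{L^2}\lesssim\lambda$. Interpolating with \eqref{K1}, we see that $\|\eta\|_{C^1}=o(1)$. By continuity, all these bounds hold for every $t\ge0$.

Put $\lambda_2=\lambda^2|\log\lambda|$. By Lemma \ref{weak},
\begin{equation}\label{lin}
\|\eta\|_{L^2}+|\varpi|\lesssim\lambda,\qquad\mathrm{dist}(\eta,\cE)\lesssim\lambda^2,\qquad
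\partial_t\eta=\cA\eta+\varpi\varrho'+\partial_xO_{L^1}(\lambda_2).
\end{equation}
Moreover $\varpi$ is the product of $\eta$ with a fixed smooth function, up to $O(\lambda_2)$.

Let $(X(t),Y(t))$ be the Lagrangian parametrization of the first curve, with $X(0)=\id$. It solves the model equation with an external stream function $\chi$. This function is the sum of $\chi[\eta_1]$, of the potential created by the perturbations of the other curves, and of $-\varpi|z|^2/2$. It is $O(\lambda)$ in every $C^k$.

Let $(X_n,Y_n)$ be the parametrization at $t_n=nT$, and let $U_n=(X_n,Y_n/\sigma)$. We consider $\sigma^2t_n\le\tau_*$ and argue as long as $U_n\in\cU_{2M}$. Proposition \ref{forced} applies on each period. It provides functions that we call $A_n$ and $\rho_n$.

\medskip
\noindent\emph{Step 2: the displacements $A_n$ do not accumulate.} By \eqref{lin}, on $[t_n,t_{n+1}]$ the function $\eta_1-\zeta$ solves $(\partial_t+\nu\partial_x+\frac12H)f=0$ up to an error $O(\lambda_2)$ in $H^{-2}$. In view of \eqref{nodrift}, we may replace $\zeta$ by $\eta_1$ in the formula for $A_n$. Also, $\chi_1$ is a smoothing linear function of $\eta$ up to $O(\lambda_2)$. The Fourier coefficients of $A_n$ therefore have the form
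\begin{equation}\label{Ak}
\widehat A_n(k)=\int_{t_n}^{t_{n+1}}e^{ik\nu t}\langle\eta(t),f_k\rangle\,dt+O(\langle k\rangle^2\lambda_2),
\end{equation}
where $\|f_k\|_{H^1}\lesssim\langle k\rangle$ and the pairing is bilinear.

Let $\tilde\cA$ be $\cA$ followed by the orthogonal projection onto $\cE$. Since $\cL\varrho'=0$, the range of $\cA$ is orthogonal to $\varrho$. So this projection only removes a multiple of $\varrho'$. The operator $\tilde\cA$ is skew-adjoint on $\cE$ for the scalar product $\langle\cL\cdot,\cdot\rangle$, and it has compact resolvent. Its nonzero eigenvalues are eigenvalues of $\cA$. Zero is not an eigenvalue: if $\tilde\cA h=0$, then $\cL h$ is a combination of $\varrho$ and locally constant functions, so $\langle\cL h,h\rangle=0$.

By (H3), the norm of $(\tilde\cA+ik\nu)^{-1}$ is $O(\langle k\rangle^C)$ for all $k\in\Z$. By duality there is $\phi_k$ in the complexification of $\cE$ such that
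\[
\cL\phi_k'+ik\nu\phi_k-f_k\in\cE^\perp,\qquad\|\phi_k\|_{L^2}\lesssim\langle k\rangle^C .
\]
The space $\cE^\perp$ is finite dimensional and consists of smooth functions, and $\cL\partial_x$ is elliptic of order one. Hence $\|\phi_k\|_{H^2}$ also grows at most polynomially. From \eqref{lin} we get
\begin{equation}\label{cob}
\frac d{dt}\big[e^{ik\nu t}\langle\eta,\phi_k\rangle\big]=e^{ik\nu t}\langle\eta,f_k\rangle+O(\langle k\rangle^C\lambda_2).
\end{equation}

Let $\Lambda=\sigma^{-a'}$, where $a'>0$ will be taken small, and define
\[
v_n(x)=\Re\sum_{|k|\le\Lambda}\langle\eta(t_n),\phi_k\rangle e^{ikx}.
\]
The Fourier tail of $A_n$ beyond $\Lambda$ is smaller than any power of $\sigma$. Thus \eqref{Ak} and \eqref{cob} give
\begin{equation}\label{vn}
\|v_n\|_{C^l}\le C_l\Lambda^{C+l}\lambda,\qquad\|v_{n+1}-v_n-A_n\|_{C^4}\lesssim\Lambda^C\lambda_2\lesssim\sigma^{2+a}.
\end{equation}

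\medskip
\noindent\emph{Step 3: removal of the long waves.} Set
\[
\tilde X_n=X_n-v_n(X_n),\qquad\tilde Y_n=Y_n\big(1+v_n'(X_n)\big).
\]
On bounded sets we have $\|f(X)\|_\XX\lesssim\|f\|_{C^2}$ and $\|f(X)-f(\tilde X)\|_\XX\lesssim\|f\|_{C^3}\|X-\tilde X\|_\XX$. Proposition \ref{forced} and \eqref{vn} therefore give, in $\XX$,
\begin{equation}\label{tilde}
\begin{aligned}
\tilde X_{n+1}-\tilde X_n&=\sigma^2T\cF^1_\sigma(U_n)+O(\sigma^{2+a}),\\
\tilde Y_{n+1}-\tilde Y_n&=\tilde\rho_n(\tilde X_n)+\sigma^3T\cF^2_\sigma(U_n)+O(\sigma^{3+a}).
\end{aligned}
\end{equation}
Here $\tilde\rho_n=[\rho_n(1+v_{n+1}')]\circ(\id-v_n)^{-1}$, and $\|\tilde\rho_n\|_{C^l}\le C_l\Lambda^{3l}$.

We claim that $F_n=\sum_{j<n}\tilde\rho_j$ is $o(\sigma)$ in $C^3$. The graph function $\tilde\eta_n=\tilde Y_n\circ\tilde X_n^{-1}$ has slope $O(\sigma)$ and is $O(\lambda)$ in $L^2$. By Proposition \ref{period}, $\|\cF_\sigma(U_n)\|_{L^2}\lesssim\sigma^{a_1}$ with $a_1=a\min(1,a_0)$. Hence \eqref{tilde} implies
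\[
\|\tilde\eta_{n+1}-\tilde\eta_n-\tilde\rho_n\|_{L^2}\lesssim\sigma^{3+a_1}.
\]
Summing over $O(\sigma^{-2})$ steps gives $\|F_n\|_{L^2}\lesssim\sigma^{1+a_1}$. We also have $\|F_n\|_{H^l}\le C_l\sigma^{-2}\Lambda^{3l}$. By interpolation,
\[
\|F_n\|_{C^3}\lesssim\|F_n\|_{H^4}\le C_l\,\Lambda^{12}\sigma^{(1+a_1)(1-4/l)-8/l}.
\]
This is $o(\sigma)$ if $l$ is large and $a'$ is small, which proves the claim.

The pair $\big(\tilde X_n,\sigma^{-1}(\tilde Y_n-F_n(\tilde X_n))\big)$ thus equals $U_n+o(1)$. By \eqref{tilde} its increments are $\sigma^2T\cF(U_n)+o(\sigma^2)$. Therefore
\[
U_n=U_0+\sigma^2T\sum_{j<n}\cF(U_j)+o(1)\quad\text{in }\XX^2 .
\]
The map $\cF$ is Lipschitz on $\cU_{2M}$. Proposition \ref{app} and Gronwall's lemma give
\begin{equation}\label{close}
\|U_n-U^{\rm app}(\sigma^2t_n)\|_{\XX^2}\le C_L\mu^2+o(1),
\end{equation}
with $C_L$ independent of $N$. For $N$ large, $U_n$ stays in $\cU_{2M}$. So \eqref{close} holds up to the last $n$ with $\sigma^2t_n\le\tau_*$.

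\medskip
\noindent\emph{Step 4: growth of the norm.} Consider this last time and the points $\xi=\eps x$ with $x$ bounded. There the derivative of $U^{2N}$ is constant up to $o(1)$. At level $r=2$ we have $\alpha=1/L$ and $B=\mp i$. Hence \eqref{close} gives
\[
X_n(\eps x)=X_n(0)+\frac{\eps x}L\big(1+O_L(\mu)\big),\qquad
\frac{Y_n'}{X_n'}(\eps x)=\sigma\big[\mathrm{const}\pm\mu L^2\Im g(x)+O_L(\mu^2)\big].
\]
Since $Y_n'/X_n'=\eta_1'\circ X_n$, it follows that
\begin{equation}\label{slope}
\eta_1'\Big(X_n(0)+\frac{\eps x}L\Big)=\sigma\big[\mathrm{const}\pm\mu L^2\Im g(x)+O_L(\mu^2)\big].
\end{equation}

Fix an odd integer $k>s$. The $k$-th derivative of $\Im g$ at $0$ is not zero. So for some step $x_0>0$ the $k$-th finite difference of $\Im g$ at $0$ is not zero. The Cauchy--Schwarz inequality in Fourier variables shows that a $k$-th difference of $\eta_1'$ with step $h$ is at most $Ch^{s-3/2}\|\eta_1\|_{H^s}$. We apply this to \eqref{slope} with $h=\eps x_0/L$, taking $N$ so large that the error is negligible. We obtain
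\[
\|\eta_1(t_n)\|_{H^s}\ge c_*\,\sigma\mu L^2(L/\eps)^{s-3/2}=c_*\,\delta L^{s+1/2},
\]
where $c_*>0$ depends only on $s$ and $g$. For large $L$ this contradicts \eqref{K1}. Theorem \ref{crit} is proved.

\subsection{Proof of Theorem \ref{main}}
It remains to show that admissible V-states are dense in each of the three families.

\subsubsection{Kirchhoff ellipses}
Let $0<Q^2<\sqrt2-1$. We have $\gamma(x)=e^{ix/2}+Qe^{-ix/2}$ and $\nu=2\Omega=\frac12(1-Q^2)\in(\frac14,\frac12)$. The identity
\[
|\gamma(x)-\gamma(x')|=|e^{ix/2}-e^{ix'/2}|\,|1-Qe^{-i(x+x')/2}|
\]
gives
\[
\cL\cos kx=\Big(\nu-\frac{1+Q^{2k}}{2k}\Big)\cos kx,\qquad\cL\sin kx=\Big(\nu-\frac{1-Q^{2k}}{2k}\Big)\sin kx .
\]
The space $\cE$ is spanned by the modes $k\ge2$. So (H1) amounts to $1-2Q^2-Q^4>0$, which is our assumption.

The nonzero eigenvalues of $\cA$ are $\pm i\omega_k$ for $k\ge2$, where $2\omega_k=\sqrt{(2k\nu-1)^2-Q^{4k}}$. They satisfy
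\[
(k-2)\nu+\tfrac12(1-2Q^2-Q^4)\le\omega_k\le(k-1)\nu-\tfrac12Q^2,
\]
so (H3) holds.

The function $\kappa$ is analytic in $Q$ on this interval. In its definition the terms with $k\ge-1$ are nonnegative, and the sum of the others tends to zero with $Q$. Hence $\kappa>0$ for small $Q$, and the zeros of $\kappa$ are isolated. Finally, (H2) holds for a dense set of $Q$. This proves (1), the endpoints being limits.

\subsubsection{Burbea's patches}
Put $\varphi=x/m$ and $\ell=m-1$. Write $\gamma=\sum\gamma_ne^{in\varphi}$, where $n\equiv1$ modulo $m$, the $\gamma_n$ are real, and $\gamma_1=1$. Let $R_{n,k}$ be the Fourier coefficients of
\[
R(\varphi,\varphi')=\log\Big|\frac{\gamma(\varphi)-\gamma(\varphi')}{e^{i\varphi}-e^{i\varphi'}}\Big| .
\]
The velocity on the boundary is $-\frac1{2\pi}\oint\log|z-\zeta|\,d\zeta$, and it must equal $i\Omega\gamma+\frac\nu m\gamma_\varphi$. Thus
\begin{equation}\label{Fou}
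\Big(\Omega+\frac{n\nu}m-\frac12\mathrm{sgn}\,n\Big)\gamma_n+\sum_ll\,R_{n,-l}\,\gamma_l=0 .
\end{equation}

At the bifurcation point $\Omega=\frac\ell{2m}$ and $\nu=\frac12$. For $k\ge1$, the linear parts of the equations $n=1+km$ and $n=1-km$ are
\[
\tfrac k2\gamma_{1+km}\qquad\text{and}\qquad\tfrac12\big((1-k)\gamma_{1-km}+\gamma_{1+km}\big).
\]
So $t=\gamma_{-\ell}$ parametrizes the curve. The quotient in $R$ equals $1-tE+O(t^2)$, where $E=\sum_{j=1}^\ell e^{-i(j\varphi+(m-j)\varphi')}$. The terms of order $t^2$ generated by $E$ enter only the equation $n=1$. Hence
\begin{equation}\label{Rexp}
\gamma=e^{i\varphi}+te^{-i\ell\varphi}+O(t^3),\qquad R=-\Re\big(tE+\tfrac12t^2E^2\big)+O(t^3).
\end{equation}
The equations $n=1+m$, $n=-\ell$ and $n=1$ now give, to leading order,
\[
\gamma_{1+m}=-\frac{\ell(\ell-1)}2t^3,\qquad\Omega-\frac{\ell\nu}m=\frac{\ell(\ell-1)}4t^2,\qquad\Omega+\frac\nu m=\frac12-\frac\ell2t^2 .
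\]
Therefore
\begin{equation}\label{nuB}
\nu=\frac12-\frac{m(m-1)}4t^2+O(t^3).
\end{equation}

We check the conditions for small $t\neq0$. At $t=0$ the operator $\cL$ multiplies $e^{ikx}$ by $\frac12-\frac1{2|k|}$. As $t\to0$, the space $\cE$ converges to the span of the modes $|k|\ge2$. This gives (H1).

In \eqref{Rexp} the only frequencies of $R$ with both entries in $m\Z\setminus\{0\}$ are $\pm(m,m)$, and they occur at order $t^2$. Up to a bounded operator of norm $O(t^3)$, the operator $\cA$ is thus the direct sum of two pieces. One is a block of size $O(t^2)$ on the modes $\pm1$. The other is the multiplier $-i(k\nu-\frac12\mathrm{sgn}\,k)$ on the modes $|k|\ge2$. By \eqref{nuB} and a Neumann series, $\mathrm{dist}(il\nu,\mathrm{spec}\,\cA)\gtrsim t^2$ for all $l\ge1$. This is (H3).

Since $\nu<\frac12$, we get $\kappa>0$ as for the ellipses. By \eqref{nuB}, (H2) holds for a dense set of $t$. This proves (2).

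\subsubsection{Doubly connected patches}
Fix $m$ and one of the signs $\pm$. The V-states of Theorem \ref{known} form a family with parameters $b\in(0,b_m^*)$ and an amplitude $|t|<t_0(b)$. Changing the sign of $t$ amounts to a rotation. The family is real analytic. This follows from the analytic form of the Crandall--Rabinowitz theorem, since the Cauchy integral depends analytically on the contours, as in \cite{HMW}.

At $t=0$ the frequencies of the outer and inner circles are $m(\frac{1-b^2}2-\Omega)$ and $m\Omega$. We number the curves so that $\nu_1>\nu_2$. Then
\[
\nu_{1,2}=\frac{m(1-b^2)}4\pm\frac{\sqrt{\Delta_m}}2>\frac12 .
\]
On the functions of angular frequency $km$, the operator $\cL$ acts by the matrix
\[
\frac1{2k}\begin{pmatrix}2k\nu_1-1&-b^{km}\\-b^{km}&2k\nu_2-1\end{pmatrix}.
\]
It is positive definite for $k\ge2$. For $k=1$ it is nonnegative, with a kernel spanned by a vector $(h_1,h_2)$. We have $h_1^2\neq h_2^2$ because $\nu_1\ne\nu_2$.

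As $t\to0$, the direction of $\varrho$ modulo constants tends to $(h_1,-h_2)\cos x$, and that of $\varrho'$ tends to the sine mode of the kernel. The limit of $\cE$ thus meets the kernel of $\cL$ only at zero. So (H1) holds for small $t\neq0$. At $t=0$ the functions $c$ and $d$ are constant and $\nu_1>\frac12$. So $\kappa>0$ for small $t$. We decrease $t_0(b)$ accordingly.

To obtain (H2) and (H3) we need two facts. Both are checked as $b\to0$ and then follow by analyticity. At $t=0$ we have
\begin{equation}\label{smallb}
\nu_1=\frac{m-1}2-\frac m2b^2+O(b^{2m}),\qquad\nu_2=\frac12+O(b^{2m}).
\end{equation}

\emph{First, the set $Z_l$ of parameters for which $il\nu_1\in\mathrm{spec}\,\cA$ is a proper analytic subset, for each $l\ge1$.} It is analytic by Fredholm theory. Indeed, the spectrum does not depend on the parametrization of the curves, and in the conformal parametrization the operator is analytic in $(b,t)$. At $t=0$ the eigenvalues are $\pm\frac i2(k\sqrt{\Delta_m}\pm\sqrt{\Delta_{km}})$. Up to $O(b^{2m})$, their moduli are $k\nu_1-\frac12$ and $\frac{k-1}2$. By \eqref{smallb}, none of them equals $l\nu_1$ when $b>0$ is small.

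\emph{Second, the Jacobian of $(\nu_1,\nu_2)$ with respect to $(b,t^2)$ is not identically zero.} Rescale the inner curve by $1/b$. Near the origin the velocity created by the outer domain is $\frac i2z+O(|z|^{m-1})$. The velocity created by the hole on the outer curve is $O(b^2)$. Since $m\ge3$, the rescaled boundary equations extend smoothly to $b=0$. There they split into two simply connected problems, with angular velocities $\Omega$ and $\frac12-\Omega$. The problem for $\Gamma_2$ is at Burbea's bifurcation value $\frac{m-1}{2m}$, and the one for $\Gamma_1$ is at the regular value $\frac1{2m}$.

The family therefore extends smoothly to $b=0$, where $\nu_2$ is given by \eqref{nuB}. By \eqref{smallb}, the Jacobian at $t=0$ is $\frac14m^2(m-1)b\,(1+o(1))$ as $b\to0$. This proves the second fact.

Every open set of parameters thus contains a closed box on which $(\nu_1,\nu_2)$ are coordinates. The operator $\cA$ differs from the skew-adjoint operator $(-\nu_j\partial_x-\frac12H)_j$ by a smoothing operator $\mathcal S$. If $\cA h=\omega h$ with $\omega\neq0$, then $\mathcal Sh=\omega^{-3}\mathcal S\cA^3h$. Hence, uniformly on the box, each large eigenvalue $\omega$ lies within $C|\omega|^{-3}$ of one of the numbers $\pm i(k\nu_j-\frac12)$. Note also that $\mathrm{dist}(\frac12,\nu_1\Z)$ is bounded below.

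Consider the segments $\{\nu_1=\mathrm{const}\}$ of the box. For all $l$ larger than some $l_*$, each segment contains a point where $l\nu_1+\frac12\in\nu_2(\Z+\frac12)$. This point is not in $Z_l$. For $l\le l_*$, the set $Z_l$ contains only finitely many segments. We may thus choose $\nu_1$ satisfying (H2) whose segment meets every $Z_l$ in a finite set.

By the Borel--Cantelli lemma, for almost every $\nu_2$ on this segment,
\[
\mathrm{dist}\big(l\nu_1+\tfrac12,\nu_2\Z\big)\ge l^{-2}\qquad\text{for all large }l .
\]
Any such point outside $\bigcup_lZ_l$ satisfies (H3). Admissible V-states are therefore dense in the family. This proves (3) and completes the proof of Theorem \ref{main}.

\end{document}
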